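\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks

\begin{document}
\title{Finite-time blow-up along a circle in the three-dimensional\\
incompressible Navier--Stokes--Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that smooth solutions of the unforced incompressible Navier--Stokes--Fourier system in $\R^3$ can
become singular in finite time. Density, heat capacity and conductivity are constant, and the viscosity grows
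like $\Theta^\alpha$ with any $\alpha>\frac{3+\sqrt5}{2}$. The initial data are smooth, agree with a state of
rest outside a compact set, and may have arbitrarily small energy. The temperature blows up exactly on a
circle, with an explicit profile, while the velocity stays in a Ladyzhenskaya--Prodi--Serrin class.\\[5pt]
{\bf Key words:} Navier--Stokes--Fourier system; temperature-dependent viscosity; viscous heating; blow-up\\
{\bf MSC 2020:} 35B44 (primary); 35Q35, 76D03, 35K58 (secondary)
\end{abstract}

\section{Introduction}
A homogeneous incompressible fluid that conducts heat and is warmed by its own friction obeys
\begin{equation}\label{NSF}
\left\{\begin{array}{ll}
u_t+u\cdot\na u+\na p=\dv\big(2\mu(\Theta)Du\big),\qquad \dv u=0, & x\in\R^3,\ t>0,\\[1mm]
\Theta_t+u\cdot\na\Theta=\Delta\Theta+2\mu(\Theta)|Du|^2, & x\in\R^3,\ t>0,\\[1mm]
u(x,0)=u_0(x),\qquad \Theta(x,0)=\Theta_0(x), & x\in\R^3.
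\end{array}\right.
\end{equation}
Here $Du$ is the symmetric part of $\na u$, and $(u,\Theta)\to(0,\Theta_\infty)$ at infinity, with
$\Theta_\infty>0$. There is no force and no heat supply, so the energy
$\int(\frac12|u|^2+\Theta-\Theta_\infty)$ is conserved.

In bounded or periodic domains, global weak solutions exist for constant coefficients (\cite{lions}) and for
classes of temperature-dependent ones (\cite{FM}, \cite{BFM}). Strong solutions are known locally in time
(\cite{chokim}), globally for small data (\cite{zhong}), and for large planar data when
$\mu(\Theta)=\Theta^\alpha$ with small $\alpha$ (\cite{dongli}).
Whether a smooth solution of \eqref{NSF} with finite energy can become singular has, to our knowledge, been
open for every smooth positive law $\mu$.

For constant $\mu$ this is the unforced Navier--Stokes problem, which is not decided by the forced blow-up
announced by OpenAI in September 2026 (see \cite{leiren}, \cite{bouzekri}). The implosions of viscous gases
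in \cite{MRRS} and \cite{guhuang} depend on an unbounded density and have no counterpart in \eqref{NSF}.
For increasing $\mu$ there is a natural reason to hope for regularity, because the fluid thickens where it is
deformed most. Tarfulea \cite{tarfulea} turned this into a priori bounds for models in which the conductivity
grows as well.

The opposite effect was found by Winkler \cite{winkler} in Kelvin--Voigt solids. His key step is to replace
the temperature by $\int_\Theta^\infty d\xi/\mu(\xi)$, a device that also appears in the thermistor problem
(\cite{AC}). If $\mu$ grows fast enough, this is a finite reserve. Viscous heating depletes it at a rate given
by the \emph{unweighted} square of the strain rate, so blow-up follows if the material cannot stop deforming.
In \cite{winkler} the deformation is sustained by an elastic stiffness proportional to the viscosity, and no
energy conservation law is available for that model.

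\medskip\noindent
{\bf Main results.}\quad
We use this idea to answer the regularity question for \eqref{NSF} in the negative when $\mu$ grows like a
sufficiently high power. We assume that $\mu\in C^\infty((0,\infty))$ is positive and that
\begin{equation}\label{mu}
\mu(\xi)=\xi^\alpha m(\xi),\qquad \alpha>\frac{3+\sqrt5}{2},\qquad
|m(\xi)-1|+\xi|m'(\xi)|=O(\xi^{-1})\quad\text{as }\xi\to\infty .
\end{equation}
Examples are $\xi^3$, $1+\xi^3$ and $(1+\xi)^3$. The law is arbitrary on any bounded range of temperatures.

By a \emph{smooth solution} on $[0,T)$ we mean a solution with $\Theta>0$ and
$(u,\Theta-\Theta_\infty)\in C^1([0,T);H^k(\R^3))$ for all $k$. It is determined by its data, by the $L^2$
estimate for the difference of two solutions and Gronwall's lemma.

Let $(r,\vartheta,z)$ be cylindrical coordinates, let $r_0>0$, and put
\[
y:=(r-r_0,z),\qquad \cC:=\{x\in\R^3 : y=0\},
\]
so that $|y|$ is the distance from $x$ to the circle $\cC$. The initial velocity is required to stretch or
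compress this circle uniaxially:
\begin{equation}\label{init}
\left\{\begin{array}{l}
u_0\in C_c^\infty(\R^3;\R^3)\text{ is solenoidal and axisymmetric without swirl, and}\\[1mm]
Du_0=h_0\big(\tfrac32 e_\vartheta\otimes e_\vartheta-\tfrac12 I\big)\text{ on }\cC\text{ for some }h_0\ne0 .
\end{array}\right.
\end{equation}
For instance, take $ru_0^r=\partial_z\zeta$ and $ru_0^z=-\partial_r\zeta$, where
$\zeta\in C_c^\infty((0,\infty)\times\R)$ equals $z\sqrt r$ near $(r_0,0)$.

\medskip\noindent
{\bf Ring-shaped hotspots.}\quad
With $q:=\frac{\alpha}{\alpha-1}$, the substitution of \cite{winkler} turns the heat equation into
\begin{equation}\label{psi}
\psi_t+u\cdot\na\psi=\Delta\psi-q\frac{|\na\psi|^2}{\psi}-2m(\Theta)|Du|^2,
\qquad \psi:=\int_\Theta^\infty\frac{d\xi}{\xi^\alpha}=\frac{\Theta^{1-\alpha}}{\alpha-1}.
\end{equation}
A fluid has no elastic stress, and a hot region can stop heating itself by moving rigidly. A ring that moves
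radially cannot do so, because its length changes: axisymmetric solenoidal fields satisfy
$2|Du|^2\ge3(u^r/r)^2$.

The main work is to show that inertia keeps a hot ring moving although its tension becomes infinite
(Lemma \ref{ring}), and that all other strain dies out inside it (Lemma \ref{velocity}). The last term in
\eqref{psi} then tends to a negative constant in the core of the ring, and $\psi$ reaches zero.

\begin{theo}\label{main}
Assume \eqref{mu} and \eqref{init}, and let $\Theta_\infty>0$. For each sufficiently small $\ell_0>0$ there is
$T_0>0$ such that for every $T\in(0,T_0)$ one can find an axisymmetric $\Theta_0\in C^\infty(\R^3)$, with
$\Theta_0\ge\Theta_\infty$ in $\R^3$ and $\Theta_0=\Theta_\infty$ for $|y|\ge\ell_0$, for which \eqref{NSF}
has a smooth solution on $[0,T)$ with the following properties.

The temperature is bounded outside each neighborhood of $\cC$. For some $\sigma>0$,
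\begin{equation}\label{profile}
\Theta(x,t)=(1+o(1))\Big\{(\alpha-1)\,\sigma\Big(T-t+\frac{\alpha-1}{8\alpha}\,
\frac{|y|^2}{|\ln|y||}\Big)\Big\}^{-\frac1{\alpha-1}}
\qquad\text{as }(y,t)\to(0,T).
\end{equation}
Moreover, there is $C>0$ such that
\begin{equation}\label{ubound}
\|u(\cdot,t)\|_{L^\infty}+\|Du(\cdot,t)\|_{L^\infty}\le C(T-t)^{-1/3}\qquad\text{for all }t\in[0,T).
\end{equation}
\end{theo}

No size condition is imposed on $u_0$, and the heat stored in a thin ring is small. This gives a second result.

\begin{theo}\label{small}
Assume \eqref{mu}, and let $\Theta_\infty>0$, $k\in\mathbb N$, $s\in[1,\alpha-1)$ and $\delta>0$. Then there
are data with $(u_0,\Theta_0-\Theta_\infty)\in C_c^\infty(\R^3)$, $\Theta_0\ge\Theta_\infty$ and
\[
\|u_0\|_{H^k}+\|\Theta_0-\Theta_\infty\|_{L^s}<\delta
\]
for which the temperature of the smooth solution of \eqref{NSF} becomes unbounded at some time $T<\delta$.
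\end{theo}

\noindent{\bf Remark.}\quad
i) By \eqref{ubound}, $u\in L^2(0,T;L^\infty)$ and $Du\in L^1(0,T;L^\infty)$. Each of these excludes blow-up
for constant viscosity. Neither is a continuation criterion for \eqref{NSF} under \eqref{mu}.

\smallskip\noindent
ii) The theorems say nothing about constant viscosity, or about a conductivity that grows as fast as $\mu$.
We do not claim that the blow-up is stable, or that the bound $\frac{3+\sqrt5}{2}\approx2.62$ is optimal.
The profile \eqref{profile} has finite energy at $t=T$ only if $\alpha>2$.

\smallskip\noindent
iii) The planar profile is taken from \cite{souplet} and \cite{CS}. Placing a lower-dimensional singularity on
a ring follows Rapha\"el \cite{raphael}, and prescribing a profile by tuning finitely many parameters in the
data goes back to \cite{BK} and \cite{MZ}. Lemma \ref{cacc} is a variant of Widman's hole-filling
argument \cite{widman}. Lemma \ref{heat} subtracts Taylor polynomials from a potential, as in pointwise
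Schauder theory.

\section{The geometry of the singularity}
\subsection{Exponents and weights}
The condition on $\alpha$ says that $1<q<\frac{1+\sqrt5}{2}$. Hence the numbers
\begin{equation}\label{exps}
\kappa:=\frac{1+q-q^2}{2+2q},\qquad \eps:=\min\Big\{\frac1{40},\frac{q-1}{10},\frac\kappa2\Big\},\qquad
\eta:=\frac\eps{28},\qquad \gamma:=\frac\eta2,\qquad \nu:=q-1+\eta
\end{equation}
are positive, and $\eps<\nu<\frac23$. We put $\sigma_0:=3h_0^2$ and
$\psi_\infty:=\Theta_\infty^{1-\alpha}/(\alpha-1)$. We shift time so that solutions live on $[-T,0)$, and we
always write $\tau:=-t$.

The following result is due to Souplet \cite{souplet}. In this form it is \cite[Theorem 2.1]{CS} for a pure
power in dimension two, where every $\alpha>1$ is subcritical.

\begin{lem}\label{soup}
Let $U$ solve $U_t=\Delta_yU+U^\alpha$ in $\R^2$, with bounded, nonnegative, radially nonincreasing and
nonconstant initial data, and suppose that $U$ blows up at $t=0$. Then
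$\bar\psi:=U^{1-\alpha}/(\alpha-1)$ satisfies
\[
\bar\psi=(1+o(1))\,\bar\rho\quad\text{as }(y,t)\to(0,0),\qquad\text{where }
\bar\rho:=\tau+\frac{|y|^2}{8q|\ln|y||}.
\]
\end{lem}

We fix one such $U$, for instance one starting from a large bump. Then
\begin{equation}\label{barpsi}
\bar\psi_t=\Delta_y\bar\psi-q|\na\bar\psi|^2/\bar\psi-1 .
\end{equation}
Let $\ell_0<\min\{\frac{r_0}8,\frac1{20}\}$ be any positive number so small that
\begin{equation}\label{l0}
\tfrac12\bar\rho\le\bar\psi\le2\bar\rho\quad\text{and}\quad4\sigma_0\bar\psi\le\psi_\infty
\qquad\text{for }|y|\le2\ell_0,\ \tau\le4\ell_0^2 .
\end{equation}
Constants $C,c>0$ may depend on $\mu$, $\Theta_\infty$, $u_0$, $r_0$, $U$ and $\ell_0$, but never on $T$.
We assume $T\le\ell_0^2/16$ and decrease $T$ finitely many times. We write $\|\cdot\|_s$ for the norm in
$L^s(\R^3)$.

With $\ell:=\min\{|y|,\ell_0\}$, we define on $\R^3\times[-T,0)$
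\[
d:=\tau+\ell^2,\qquad \rho:=\tau+\frac{\ell^2}{8q|\ln\ell|},\qquad
w:=d^\gamma\Big(\frac d\rho\Big)^2\Big(\frac\rho\tau\Big)^{2/3}.
\]
We have $\tau\le\rho\le d\le\frac12$ and $d\le C\rho|\ln d|$. Therefore
\begin{equation}\label{w}
\tau^\gamma(\rho/\tau)^{2/3}\le w\le Cd^{\gamma/2}(\rho/\tau)^{2/3}.
\end{equation}
Both $\sqrt d$ and $\sqrt\rho$ are $1$-Lipschitz in $x$. So on $B(x,\frac12\sqrt\rho)\times(t-\rho,t]$, the
functions $d$ and $\rho$ are comparable to their values at $(x,t)$.

We measure functions by the local H\"older norm
\[
\la g\ra(x,t):=\sup_{B_{x,t}}|g(\cdot,t)|+\rho(x,t)^{1/8}\,[g(\cdot,t)]_{C^{1/4}(B_{x,t})},\qquad
B_{x,t}:=B\big(x,\tfrac14\sqrt{\rho(x,t)}\big),
\]
which satisfies $\la g_1g_2\ra\le\la g_1\ra\la g_2\ra$. On balls in $\R^3$ of radius between $\frac12$ and
$1$ we shall use the interpolation inequality
\begin{equation}\label{interp}
\|g\|_{L^\infty}\le C\|g\|_{L^2}^{1/7}\|g\|_{C^{1/4}}^{6/7}.
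\end{equation}

The core of the ring is described by the radii $R_0:=\tau^{9/20}$ and $R_1:=\tau^{2/5}$. Since
$\rho\ge c(\tau+\ell^2/|\ln\tau|)$ and $q>1$, integration in $y$ gives
\begin{equation}\label{ints}
\int_{|y|<\ell_0}\rho^{-q}\,dx\le C\tau^{1-q}|\ln\tau|,\qquad
\int_{R_0<|y|<\ell_0}\rho^{-q}\,dx\le C|\ln\tau|^qR_0^{2-2q}\le C\tau^{\eps-\nu}.
\end{equation}
For small $T$ the same lower bound shows that
\begin{equation}\label{outer}
\tau/\rho\le\tau^{1/11}\qquad\text{if }|y|\ge R_0 .
\end{equation}

\subsection{An approximate solution}
Fix a smooth $\chi=\chi(|y|)$ with values in $[0,1]$, equal to $1$ for $|y|\le\ell_0/2$ and supported in
$\{|y|<\ell_0\}$. For $\sigma\in[\sigma_0/2,2\sigma_0]$ we wrap the planar profile around $\cC$ by setting
\[
\Psi_\sigma:=\sigma\chi\bar\psi+(1-\chi)\psi_\infty,\qquad
E_\sigma:=\partial_t\Psi_\sigma-\Delta\Psi_\sigma+q\frac{|\na\Psi_\sigma|^2}{\Psi_\sigma}+\sigma .
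\]

\begin{lem}\label{approx}
There is a bounded nondecreasing function $\omega$ with $\omega(0+)=0$ such that, uniformly in $\sigma$,
\[
\Psi_\sigma\ge c\rho,\quad \la\Psi_\sigma\ra\le C\rho,\quad
|\partial_t\Psi_\sigma|+|\na^2\Psi_\sigma|\le C,\quad
\la\na\Psi_\sigma\ra\le\omega(d)\sqrt\rho,\quad \la E_\sigma\ra\le C\sqrt\rho .
\]
\end{lem}
\begin{proof}
Fix $(y,t)$ with $|y|\le\ell_0$, and let $\rho=\bar\rho(y,t)$. The function
$\rho^{q-1}U(y+\sqrt\rho\,\xi,t+\rho s)$ solves the same equation as $U$. By \eqref{l0} it lies between two
positive constants for $|\xi|<\frac12$ and $-1<s\le0$. Interior parabolic estimates give
$|\na^j\bar\psi|\le C\rho^{1-j/2}$ for $j\le3$, and $|\bar\psi_t|\le C$.

Since $|\na\sqrt{\bar\rho}|\le|\ln|y||^{-1/2}$, Lemma \ref{soup} shows that the oscillation of
$\bar\psi(\cdot,t)$ on the disc of radius $\frac12\sqrt\rho$ about $y$ is $o(\rho)$ as $d\to0$. Interpolation
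with the bound for $\na^2\bar\psi$ yields $\la\na\bar\psi\ra=o(\sqrt\rho)$.

For $|y|<\ell_0/2$, \eqref{barpsi} and $\Delta=\Delta_y+r^{-1}\partial_r$ give
$E_\sigma=-\sigma r^{-1}\partial_r\bar\psi$. For $|y|\ge\ell_0/4$, both $\rho$ and $\Psi_\sigma$ are bounded
below, and $E_\sigma$ and $\na E_\sigma$ are bounded. All claims follow.
\end{proof}

\section{The flow around a ring of unbounded viscosity}
In this section the viscosity is a given axisymmetric function $\lambda(x,t)$. We assume that it is Lipschitz
on $\R^3\times[-T,t]$ for each $t<0$, and that
\begin{equation}\label{lam}
\lambda\ge\Lambda^{-1}\rho^{-q},\qquad \la\lambda\ra\le\Lambda\rho^{-q},\qquad
|\lambda_t|\le\Lambda\,\frac\lambda\tau\Big(\frac\tau\rho\Big)^{1/3}
\end{equation}
for some $\Lambda\ge1$. The constants and the smallness of $T$ may depend on $\Lambda$, but not otherwise on
$\lambda$. We study
\begin{equation}\label{NS}
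u_t+u\cdot\na u+\na p=\dv(2\lambda Du),\qquad \dv u=0,\qquad u(\cdot,-T)=u_0 .
\end{equation}

\subsection{Solvability and pointwise bounds for the strain rate}
Let $\mathcal W:=W^{2,1}_2\cap W^{2,1}_{40}$. Its elements are continuous in time with values in
$H^1\cap C^{1,1/4}$. Local solvability in this space reduces to scalar parabolic theory.

\begin{lem}\label{loc}
There are $t_{max}\in(-T,0]$ and a unique solution of \eqref{NS} that belongs to
$\mathcal W(\R^3\times(-T,t))$ for all $t<t_{max}$, and that is unbounded if $t_{max}<0$. It is axisymmetric
without swirl, and $\|u\|_2\le\|u_0\|_2$.
\end{lem}
\begin{proof}
Let $Q:=\na\Delta^{-1}\dv$, which is bounded on $L^2$ and $L^{40}$, and let
$(\Gamma u)_i:=\sum_j\partial_iu_j\,\partial_j\lambda$. For every vector field $u$,
\[
\dv(\lambda\Delta u+2Du\,\na\lambda)=2\dv\Gamma u+\dv(\lambda\na\dv u).
\]
Hence solutions of
\begin{equation}\label{scalar}
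u_t-\lambda\Delta u=2Du\,\na\lambda-2Q\Gamma u-(I-Q)(u\cdot\na u)
\end{equation}
satisfy $(\dv u)_t=\dv(\lambda\na\dv u)$ and remain solenoidal. So \eqref{scalar} is equivalent to \eqref{NS}.

The right side of \eqref{scalar} is of first order. The $L^p$ theory for $\partial_t-\lambda\Delta$
(\cite{krylov}) and a contraction argument therefore give a unique local solution. While $u$ is bounded, the
$L^s$ norm of the right side is at most a multiple of $\|\na u\|_s$ for $s=2,40$, so the solution continues.
The symmetry follows from uniqueness, applied to rotations about the axis and reflections in planes
containing it. Testing with $u$ gives the last claim.
\end{proof}

To pass from integral to pointwise bounds we need a Schauder estimate that requires no modulus of continuity
in time. In the next lemma $B_a:=B(0,a)$.

\begin{lem}\label{schauder}
Let $s_0\in(0,1]$ and $J:=[-s_0,0]$. Let $\tilde\lambda\ge1/\Lambda$ be continuous with
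$\sup_J\|\tilde\lambda\|_{C^{1/4}(B_1)}\le\Lambda$, and let $v\in C(J;C^{1,1/4}(\overline{B_1}))$ solve
\[
v_s+\na\pi=\dv(2\tilde\lambda Dv)+g,\qquad\dv v=0\qquad\text{in }B_1\times J .
\]
Put $N_0:=0$ if $s_0=1$, and $N_0:=\|\na v(\cdot,-s_0)\|_{C^{1/4}(B_1)}$ otherwise. Then
\[
\|Dv(\cdot,0)\|_{C^{1/4}(B_{1/2})}\le C(\Lambda)N,\qquad
N:=\sup_J\|Dv\|_{L^2(B_1)}+\|g\|_{L^3(J;L^{40}(B_1))}+N_0 .
\]
\end{lem}
\begin{proof}
The vorticity $\Omega:=\curl v$ solves $\Omega_s=\curl\dv(2\tilde\lambda Dv)+\curl g$. Its mean against a fixed
test function of integral one therefore varies by at most $CN$ over $J$. We subtract a steady rigid rotation
from $v$ so that this mean vanishes at $s=-s_0$. This changes neither $Dv$ nor the equation, and it multiplies
$N_0$ by at most a constant. Korn's inequality now gives $\sup_J\|\na v\|_{L^2(B_1)}\le CN$.

Let $J_a:=[-a,0]$ if $s_0=1$, and $J_a:=J$ otherwise. For $\frac12\le a<a'\le1$ put
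\[
\Phi(a):=\sup_{J_a}\|\na v\|_{C^{1/4}(B_a)},\qquad L:=N+\|\na v\|_{L^\infty(B_{a'}\times J_{a'})}.
\]
Fix $x_0\in B_a$ and $R:=c_0(a'-a)$ with $c_0\le\frac14$. Let $\zeta$ be a cutoff equal to $1$ on
$B(x_0,R)\times J_a$ and supported in $B(x_0,2R)\times J_{a'}$. We take it independent of $s$ if $s_0<1$, and
zero at $s=-a'$ otherwise. With $\lambda_0(s):=\tilde\lambda(x_0,s)$ and $G:=2(\tilde\lambda-\lambda_0)Dv$,
the product rule gives
\[
(\partial_s-\lambda_0\Delta)(\zeta\Omega)=\curl\dv(\zeta G)+\dv G_1+G_0,
\]
where
\[
[\zeta G]_{C^{1/4}}\le CR^{1/4}\Phi(a')+CL,\qquad \|G_0\|_{L^3L^{40}}+\|G_1\|_{L^3L^{40}}\le CR^{-2}L .
\]

After a change of the time variable this is the heat equation, and we use Duhamel's formula. The first term
contributes at most $C\sup_s[\zeta G]_{C^{1/4}}$ to $[\zeta\Omega]_{C^{1/4}}$. To see this for two points
$x,x'$, split the integral at time lag $|x-x'|^2$ and use
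$\|\na^je^{s\Delta}F\|_\infty\le Cs^{1/8-j/2}[F]_{C^{1/4}}$ for $j=2,3$. For the other terms we use
\[
[\na^je^{s\Delta}F]_{C^{1/4}}\le Cs^{-j/2-1/8-3/80}\|F\|_{40},\qquad j=0,1.
\]
These powers of $s$ are locally in $L^{3/2}$, since $\frac58+\frac3{80}<\frac23$. The initial value
contributes at most $CR^{-1/4}N_0$. Thus
\[
\sup_{J_a}\,[\Omega]_{C^{1/4}(B(x_0,R))}\le CR^{1/4}\Phi(a')+CR^{-2}L .
\]

Since $-\Delta v=\curl\Omega$, the same bound holds for $\na v$ on $B(x_0,R/2)$. As $x_0$ is arbitrary, it
holds for $\Phi(a)$. By \eqref{interp}, $L\le N+CN^{1/7}\Phi(a')^{6/7}$. Choosing $c_0$ small and using Young's
inequality, we obtain
\[
\Phi(a)\le\tfrac12\Phi(a')+C(a'-a)^{-14}N .
\]
Because $\Phi(1)<\infty$, the usual iteration over radii (\cite[Lemma V.3.1]{giaquinta}) yields
$\Phi(\frac12)\le CN$.
\end{proof}

We now argue by continuity. Put $A(t):=\int2\lambda|Du|^2\,dx$. In Lemmas \ref{point}--\ref{energy} we suppose
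that $t_1\in(-T,t_{max})$ is such that
\begin{equation}\label{boot}
A(t)+\int_{-T}^t\|u_t\|_2^2\le\tau^{-\nu},\qquad \|Du(\cdot,t)\|_\infty^2\le\tau^{-\frac13-\frac\nu2}
\qquad\text{for all }t\in[-T,t_1].
\end{equation}
The estimates in these lemmas hold on $[-T,t_1]$, with constants independent of $t_1$. The first one shows
that the strain rate is better controlled where the viscosity is large.

\begin{lem}\label{point}
If \eqref{boot} holds, then
\begin{gather}
\la Du\ra\le CM,\qquad\text{where } M^2:=\rho^{q-1}\tau^{-\nu}=(\rho/\tau)^{q-1}\tau^{-\eta}\ge1,\label{DuM}\\
\|Du\|_\infty+\|u\|_{C^{9/10}(\R^3)}\le C\tau^{-\nu/2},\qquad \|u\cdot\na u\|_2\le C\tau^{-\nu}.\label{glob}
\end{gather}
\end{lem}
\begin{proof}
Since $\lambda\ge1/\Lambda$ and $\|u\|_2\le C$, the inequalities of Korn and Morrey give
\begin{equation}\label{KM}
\|u\|_{C^{9/10}}+\|\na u\|_2+\|\na u\|_{40}\le C\big(1+A^{1/2}+\|Du\|_\infty\big).
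\end{equation}
By \eqref{boot}, $\|u\cdot\na u\|_{40}\le C\tau^{-1/3-\nu/2}$. So the norm of $u\cdot\na u$ in
$L^3(-T,t;L^{40})$ is at most $C\tau^{-\nu/2}$.

Fix $(x,t)$ with $t>-T$, and let $\rho=\rho(x,t)$ and $l:=\frac12\sqrt\rho$. We apply Lemma \ref{schauder} to
\[
v(\xi,s):=l^{-1}u(x+l\xi,t+l^2\rho^qs),\qquad s_0:=\min\Big\{1,\frac{t+T}{l^2\rho^q}\Big\}.
\]
The coefficient is $\tilde\lambda=\rho^q\lambda$, which is admissible by \eqref{lam}, and
$g=-l\rho^q\,u\cdot\na u$. We have $N_0\le C\le CM$ and
\[
\|g\|_{L^3L^{40}}\le Cl^{\frac13-\frac3{40}}\rho^{2q/3}\tau^{-\nu/2}\le CM .
\]
If $|y|<\ell_0$, the ball $B(x,l)$ has at least $c/l$ disjoint rotated copies. Otherwise $l\ge c$. In both cases
axisymmetry gives
\begin{equation}\label{mean}
l^{-3}\int_{B(x,l)}|Du|^2\le C\rho^{q-1}A\le CM^2
\end{equation}
at all times involved. This proves \eqref{DuM}. Since $\rho\le1$, \eqref{glob} follows from \eqref{DuM} and
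\eqref{KM}.
\end{proof}

\subsection{Persistence of the hoop strain}
Near $\cC$ we identify an axisymmetric field without swirl with the planar field $(u^r,u^z)$, regarded as a
function of $y$. It is solenoidal exactly when $\dv_y(ru)=0$. The measures $dx=2\pi r\,dy$ and $dy$ are
comparable there.

Let $h[u]:=u^r/r$ be the hoop strain rate, and let $Zu$ be the trace-free symmetric part of $\na_yu$. For
solenoidal $u$, the tensor $Du$ has the two blocks $Zu-\frac12h[u]I$ and $h[u]$. Hence two such fields satisfy
\begin{equation}\label{split}
2Du:D\varphi=3h[u]h[\varphi]+2Zu:Z\varphi .
\end{equation}
Condition \eqref{init} says that $Zu_0=0$ and $h[u_0]=h_0$ on $\cC$.

Let $\bar u(t)$ be the value of $(u^r,u^z)$ at $y=0$. The next lemma shows that the ring is not brought to
rest. It is the source of our restriction on $\alpha$.

\begin{lem}\label{ring}
If \eqref{boot} holds, then $|\bar u(t)-\bar u(t')|\le C|t'|^\eps$ for $-T\le t'\le t\le t_1$.
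\end{lem}
\begin{proof}
By summation over dyadic intervals we may assume $|t'|\le2\tau$. Put $g:=u(\cdot,t)-u(\cdot,t')$ and
$R:=\tau^{1/(2+2q)}\ge\sqrt\tau$. By \eqref{boot} and \eqref{DuM},
\[
\|g\|_2\le\tau^{(1-\nu)/2},\qquad |Dg|\le CR^{q-1}\tau^{-\nu/2}\quad\text{for }|y|\le R .
\]
From $(g(y)-g(0))\cdot y=\int_0^1y\cdot Dg(sy)y\,ds$ we get
$|g(0)\cdot y|\le R|g(y)|+CR^{q+1}\tau^{-\nu/2}$ for $|y|\le R$. Taking quadratic means over this disc gives
\[
|g(0)|\le C\big(R^{-1}\tau^{1/2}+R^q\big)\tau^{-\nu/2}=2C\tau^{\kappa-\eta/2}\le2C\tau^\eps .\qedhere
\]
\end{proof}

In particular $|\bar u|\le C$. Put $k:=\bar u^r(t_1)/r_0$ and $S:=\tau^{9/25-\nu/2}$, so that
$R_1\le S\le\tau^\eps$. By \eqref{glob} and Lemma \ref{ring},
\begin{equation}\label{osc}
|u-\bar u(t)|\le CS\quad\text{and}\quad|h[u]-k|\le C\tau^\eps\qquad\text{for }|y|\le R_1 .
\end{equation}

In the core, $\lambda_t/\lambda$ may be of order $1/\tau$, which is too large for a direct energy estimate. We
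therefore show that the inner core carries only a small part of
\[
X(t):=\int_{|y|<R_1}\lambda|Zu|^2\,dx .
\]

\begin{lem}\label{cacc}
If \eqref{boot} holds, then for almost every $t$,
\[
\int_{|y|<R_0}\lambda|Zu|^2\,dx\le\frac{CX}{|\ln\tau|}+C\tau^{\eps-\nu}+C\tau^{\frac{19}{25}-\frac\nu2}\|u_t\|_2 .
\]
\end{lem}
\begin{proof}
At least $c|\ln\tau|$ disjoint dyadic annuli lie between the radii $R_0$ and $R_1$. One of them,
$\cA=\{R<|y|<2R\}$, satisfies
\begin{equation}\label{pigeon}
\int_\cA\lambda|Zu|^2\le CX/|\ln\tau| .
\end{equation}
By \eqref{lam}, $\sup_\cA\lambda\le C\inf_\cA\lambda$.

We construct a solenoidal test field. For $e\in\R^2$ let $\mathcal Le$ be the trace-free symmetric part of
$e\otimes(1,0)$, so that $Z(ru)=rZu+\mathcal Lu$. On $\{|y|<2R\}$ define
\[
v:=ru-r_0\bar u-(\mathcal L\bar u)y .
\]
Then $\dv_yv=0$. By \eqref{osc}, $|v|\le CS$ and $Zv=rZu+\mathcal L(u-\bar u)=rZu+O(S)$.

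Let $b$ be the $L^2(\cA)$ projection of $v$ onto the planar infinitesimal rigid motions. Then $|b|\le CS$ for
$|y|<2R$. As $Zv$ is the full symmetric gradient of $v$, Korn's inequality gives
\[
R^{-1}\|v-b\|_{L^2(\cA)}+\|\na_y(v-b)\|_{L^2(\cA)}\le C\|Zu\|_{L^2(\cA)}+CRS .
\]
Write $v-b=\na_y^\perp\zeta$ on the disc $\{|y|<2R\}$, with $\zeta$ of mean zero on $\cA$. Take a standard
cutoff $\chi_R$ supported in this disc and equal to $1$ for $|y|\le R$, and set
\[
\varphi:=r^{-1}\na_y^\perp(\chi_R\zeta).
\]
This field is solenoidal in $\R^3$, and $|\varphi|+|h[\varphi]|\le CS$. Using
$rZ\varphi=Z(r\varphi)-\mathcal L\varphi$, and Poincar\'e's inequality for $\zeta$ on $\cA$, we find
\[
Z\varphi=Zu+O(S)\quad\text{for }|y|<R,\qquad \|Z\varphi\|_{L^2(\cA)}\le C\|Zu\|_{L^2(\cA)}+CRS .
\]

We test \eqref{NS} with $\varphi$. By \eqref{split} and the Cauchy--Schwarz inequality,
\[
\int_{|y|<R}\lambda|Zu|^2\le C\int_\cA\lambda|Zu|^2+CSA^{1/2}\Big(\int_{|y|<\ell_0}\lambda\Big)^{1/2}
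+CRS\big(\|u_t\|_2+\|u\cdot\na u\|_2\big).
\]
By \eqref{boot} and \eqref{ints}, the second term on the right is at most $CS\tau^{-\nu}\le C\tau^{\eps-\nu}$.
Moreover $RS\le\tau^{19/25-\nu/2}\le\tau^\eps$. The claim now follows from \eqref{pigeon} and \eqref{glob}.
\end{proof}

With this we can show that the dissipation is dominated by its hoop part.

\begin{lem}\label{energy}
If \eqref{boot} holds and $T$ is small, then
\[
X(t)+\int_{-T}^t\|u_t\|_2^2\le C\tau^{\eps-\nu},\qquad A(t)\le C\tau^{1-q}|\ln\tau| .
\]
\end{lem}
\begin{proof}
Let $n:=\nu-\eps>0$, and put
\[
W:=2|Du|^2-3k^2\mathbf 1_{\{|y|<\ell_0\}},\qquad Y(t):=\int\lambda W\,dx+C_1\tau^{-n}.
\]
By \eqref{split} and \eqref{osc}, $W=2|Zu|^2+O(\tau^\eps)$ for $|y|<R_1$. In view of \eqref{ints} we can
therefore fix $C_1$ so that $Y\ge2X$. Since $|Zu_0|\le C|y|$ near $\cC$ and $u_0\in C_c^\infty$, the same facts
give $Y(-T)\le CT^{-n}$.

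Testing \eqref{NS} with $u_t$ yields
\[
Y'+2\|u_t\|_2^2=\int\lambda_tW-2\int(u\cdot\na u)\cdot u_t+nC_1\tau^{-n-1}.
\]
For $|y|<R_0$ we use $|\lambda_t|\le C\lambda/\tau$. For $|y|\ge R_0$, \eqref{lam} and \eqref{outer} give
$|\lambda_t|\le C\lambda\tau^{\eps-1}$. Hence, by \eqref{boot} and \eqref{ints},
\[
\int\lambda_tW\le\frac C\tau\int_{|y|<R_0}\lambda|Zu|^2+C\tau^{-n-1}.
\]
We insert Lemma \ref{cacc} and \eqref{glob}, and absorb $\|u_t\|_2$ by Young's inequality. This produces the
powers $\tau^{-12/25-\nu}$ and $\tau^{-2\nu}$, both at most $\tau^{-n-1}$. For small $T$ we arrive at
\[
Y'+\|u_t\|_2^2\le\frac{CY}{\tau|\ln\tau|}+C\tau^{-n-1}\le\frac n{2\tau}Y+C\tau^{-n-1}.
\]
Thus $(\tau^{n/2}Y)'\le C\tau^{-n/2-1}$, and so $Y\le C\tau^{-n}$. A second integration bounds
$\int_{-T}^t\|u_t\|_2^2$. Finally $A\le Y+3k^2\int_{|y|<\ell_0}\lambda$ and $n<q-1$, so \eqref{ints} gives the
bound for $A$.
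\end{proof}

These estimates improve \eqref{boot}. They also identify the limit of the source term in \eqref{psi}.

\begin{lem}\label{velocity}
Assume \eqref{lam}, and let $T$ be small. Then $t_{max}=0$ and \eqref{glob} holds on $[-T,0)$. Moreover, there
is $h_*\in\R$ such that for all $t\in[-T,0)$,
\begin{equation}\label{hstar}
\Big|\frac{\bar u^r(t)}{r_0}-h_*\Big|\le C\tau^\eps,\qquad\text{in particular}\quad|h_0-h_*|\le CT^\eps,
\end{equation}
and
\begin{equation}\label{source}
\big\la 2|Du|^2-3h_*^2\big\ra\le C\tau^\eta(\rho/\tau)^{2/3}.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{ints}, both inequalities in \eqref{boot} are strict at $t=-T$ if $T$ is small. Since
$q-1<\nu<\frac23$, Lemma \ref{energy} and \eqref{glob} improve them by a factor $\frac12$ on any interval
$[-T,t_1]$ where they hold. So they hold up to $t_{max}$, and $t_{max}=0$ by \eqref{glob} and Lemma \ref{loc}.
Lemma \ref{ring} gives \eqref{hstar}.

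Let $|y|\ge R_0$. We use \eqref{DuM}, \eqref{outer} and $\frac53-q>\frac1{21}$. The left side of \eqref{source}
is then at most
\[
CM^2=C\tau^{-\eta}(\tau/\rho)^{\frac53-q}(\rho/\tau)^{2/3}\le C\tau^{\frac1{231}-\eta}(\rho/\tau)^{2/3}.
\]
This suffices because $2\eta<\frac1{231}$.

Let $|y|<R_0$. Then $B_{x,t}\subset\{|y|<R_1\}$. As in \eqref{mean}, the mean of $|Zu|^2$ over $B_{x,t}$ is at
most $C\rho^{q-1}X\le CM^2\tau^\eps$. Also $\la Zu\ra\le CM$. The rescaled form of \eqref{interp} gives
$\sup_{B_{x,t}}|Zu|\le CM\tau^{\eps/14}=CM\tau^{2\eta}$. Therefore
\[
\la|Zu|^2\ra\le2\la Zu\ra\sup_{B_{x,t}}|Zu|\le CM^2\tau^{2\eta}=C\tau^\eta(\rho/\tau)^{q-1}.
\]
By \eqref{glob} and \eqref{hstar}, $\la h[u]-h_*\ra\le C\tau^\eps+CS\le C\tau^\eps$. Now \eqref{split} yields
\eqref{source}.
\end{proof}

\section{Blow-up in the coupled system}
\subsection{Heat potentials that vanish to second order on the circle}
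The correction to $\Psi_\sigma$ must be smaller than $\rho$. We achieve this by subtracting a Taylor polynomial,
whose coefficients will determine $\Theta_0$. For measurable axisymmetric $f$ on $\R^3\times(-T,0)$, let
\[
\|f\|_*:=\operatorname*{ess\,sup}_{t}\ \sup_x\ \frac{\la f\ra}{w}.
\]

\begin{lem}\label{heat}
To each $f$ with $\|f\|_*<\infty$ one can assign, linearly, a polynomial $P(y,t)$ of degree at most two, with
coefficients bounded by $CT^\gamma\|f\|_*$, such that
\[
\phi=\cK f:=\int_{-T}^te^{(t-s)\Delta}f(\cdot,s)\,ds-\chi P,\qquad \cR f:=-(\partial_t-\Delta)(\chi P)
\]
satisfy $\phi_t-\Delta\phi=f+\cR f$ and $\|\cR f\|_*\le CT^\gamma\|f\|_*$. If $\|f\|_*\le1$, then
\begin{equation}\label{phi}
\la\phi\ra\le C\rho\Big(\frac\tau\rho\Big)^{2/3}w,\qquad
\la\na\phi\ra\le C\sqrt\rho\,\Big(\frac\tau\rho\Big)^{3/8}w,\qquad
|\na^2\phi|+|\phi_t|\le Cw .
\end{equation}
\end{lem}
\begin{proof}
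Let $\|f\|_*\le1$. For $a\in(0,T)$ put $w_a:=w(\cdot,-a)$ and $H_a(\cdot,t):=e^{(t+a)\Delta}f(\cdot,-a)$. At time
$-a$, the functions $\sqrt d$ and $\sqrt\rho$ are $1$-Lipschitz and at least $\sqrt a$. With
$\xi:=|x-x'|/\sqrt a$, this gives $w_a(x')\le w_a(x)(1+\xi)^8$ and
\[
|f(x',-a)-f(x,-a)|\le Cw_a(x)\,\xi^{1/4}(1+\xi)^8 .
\]
The derivatives of the heat kernel have Gaussian decay and mean zero. Hence for $0\le\tau<a$,
\begin{equation}\label{Ha}
|H_a|\le Cw_a,\qquad |\na^jH_a|\le C_j\,w_a\,(a-\tau)^{-j/2}\Big(\frac{a-\tau}a\Big)^{1/8}\quad(j\ge1).
\end{equation}

Regard $H_a$ as a function of $(y,t)$. Let $P_a$ be its Taylor polynomial at $(0,0)$ of parabolic degree two,
where $t$ counts twice. Since $w_a=a^\gamma$ on $\cC$, its coefficients of degree $i$ are $O(a^{\gamma-i/2})$.
So $P:=\int_0^TP_a\,da$ is well defined, with coefficients $O(T^\gamma)$.

The function $(\partial_t-\Delta)P_a$ does not depend on $t$, and it vanishes on $\cC$ because $H_a$ is caloric.
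Thus $\cR f$ vanishes on $\cC$, and $|\cR f|+|\na\cR f|\le CT^\gamma$. It follows that
$\la\cR f\ra\le CT^\gamma\sqrt d\le CT^\gamma w$.

Now fix $(x,t)$, and let $d,\rho,w$ denote the values at this point. We claim that on $B_{x,t}$,
\begin{equation}\label{claim}
\la\phi\ra\le Cd^{2+\gamma}/\rho,\qquad|\na\phi|\le C\sqrt\tau\,w,\qquad|\na^2\phi|\le Cw .
\end{equation}
Let $a_1:=\min\{2d,T\}$. If $a_1<T$, then $\chi=1$ on $B_{x,t}$, because $T\le\ell_0^2/16$. So in all cases, on
this ball,
\[
\phi=\int_\tau^{a_1}H_a\,da-\chi\int_0^{a_1}P_a\,da+\int_{a_1}^T(H_a-P_a)\,da=:\phi_1+\phi_2+\phi_3 .
\]

The bounds for the coefficients of $P_a$ give $|\na^j\phi_2|\le Cd^{1+\gamma-j/2}$ for $j\le2$.

For $a\ge2d$, \eqref{Ha} shows that the derivatives of $H_a$ of parabolic order $i$ are $O(a^{\gamma-i/2})$ on
$\{|y|\le2\sqrt d\}\times[-d,0]$. By Taylor's formula,
$|\na^j(H_a-P_a)|\le Ca^{\gamma-3/2}d^{(3-j)/2}$ there for $j\le2$. Since $\gamma<\frac12$, integration gives
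$|\na^j\phi_3|\le Cd^{1+\gamma-j/2}$. As $\rho\le d$, $d^{1/2+\gamma}\le\sqrt\tau\,w$ and $d^\gamma\le w$, both
$\phi_2$ and $\phi_3$ satisfy \eqref{claim}.

In $\phi_1$ we write $a=\tau+s$. For $a\le2d$ we have, on $B_{x,t}$,
\[
w_a\le Cd^{2+\gamma}(\rho+s)^{-4/3}(\tau+s)^{-2/3}\le Cw\Big(\frac\tau{\tau+s}\Big)^{2/3}.
\]
We apply \eqref{Ha}, interpolating between $j=0$ and $j=1$ for the H\"older seminorm:
\begin{align*}
\la\phi_1\ra&\le Cd^{2+\gamma}\int_0^\infty(\rho+s)^{-4/3}s^{-2/3}\big(1+(\rho/s)^{1/8}\big)\,ds
\le Cd^{2+\gamma}/\rho,\\
|\na\phi_1|&\le Cw\int_0^\infty\Big(\frac\tau{\tau+s}\Big)^{2/3}s^{-1/2}\,ds\le C\sqrt\tau\,w,\\
|\na^2\phi_1|&\le Cw\int_0^\infty\Big(\frac\tau{\tau+s}\Big)^{2/3}s^{-7/8}(\tau+s)^{-1/8}\,ds\le Cw .
\end{align*}
This proves \eqref{claim}. Its first bound is the first bound in \eqref{phi}. Interpolating the other two gives
$\la\na\phi\ra\le C\rho^{1/8}\tau^{3/8}w$, which is the second. The equation for $\phi$ then bounds $\phi_t$.
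\end{proof}

\subsection{A fixed point argument}
For $\delta\in(0,1]$ let
\[
\mathcal S:=\{f:\|f\|_*\le\delta\}\times[\sigma_0/2,2\sigma_0],\qquad
\mathcal H:=L^2\big(\R^3\times(-T,0);\,w^{-2}e^{-|x|}\,dx\,dt\big).
\]
The set $\mathcal S$ is bounded and convex in $\mathcal H\times\R$. It is closed by the Arzel\`a--Ascoli theorem,
applied at almost every time. Given $(f,\sigma)\in\mathcal S$, we put
\[
\phi:=\cK f,\qquad\psi:=\Psi_\sigma+\phi,\qquad\Theta:=\big((\alpha-1)\psi\big)^{1-q},\qquad\lambda:=\mu(\Theta).
\]
By \eqref{w} and Lemmas \ref{approx} and \ref{heat}, there is $\delta_0>0$, independent of $T$, such that for
$\delta\le\delta_0$,
\begin{equation}\label{psib}
|\phi|\le C\delta\rho\,d^{\gamma/2},\qquad\psi\ge\tfrac12\Psi_\sigma\ge c\rho,\qquad\la\psi\ra\le C\rho,\qquad
|\psi_t|\le C(\rho/\tau)^{2/3}.
\end{equation}
Here and below the constants do not depend on $\delta$.

Thus $\Theta$ is comparable to $\rho^{1-q}$. By \eqref{mu}, $\lambda$ satisfies \eqref{lam} with some $\Lambda$
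independent of $f$, $\sigma$ and $T$. It is Lipschitz on $\R^3\times[-T,t]$ for $t<0$, and
\begin{equation}\label{m}
\la m(\Theta)-1\ra\le C\rho^{q-1}.
\end{equation}
Let $u$ and $h_*$ be given by Lemma \ref{velocity}. We define $\mathcal F(f,\sigma):=(\tilde f,3h_*^2)$, where
\begin{equation}\label{map}
\tilde f:=-\cR f-E_\sigma-q\Big(\frac{|\na\psi|^2}\psi-\frac{|\na\Psi_\sigma|^2}{\Psi_\sigma}\Big)
-u\cdot\na\psi-\big(2m(\Theta)|Du|^2-3h_*^2\big).
\end{equation}

\begin{lem}\label{self}
There is $\delta\in(0,\delta_0]$ such that $\mathcal F(\mathcal S)\subset\mathcal S$ for all small $T$.
\end{lem}
\begin{proof}
By \eqref{hstar}, $3h_*^2\in[\sigma_0/2,2\sigma_0]$ for small $T$. By \eqref{w} and $\eta=2\gamma$,
\[
\rho^\eta\le\tau^\eta(\rho/\tau)^{2/3}\le T^\gamma w .
\]
So Lemma \ref{heat}, Lemma \ref{approx}, \eqref{source} and \eqref{m} bound the first, second and last terms in
\eqref{map} by $CT^\gamma$ in $\|\cdot\|_*$.

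Next, \eqref{phi} and \eqref{w} give
$\la\na\psi\ra\le C\sqrt\rho\,(\rho/\tau)^{7/24}\le C\tau^{3/8}(\rho/\tau)^{2/3}$. Since
$\la u\ra\le C\tau^{-1/3}$ by \eqref{glob},
\[
\la u\cdot\na\psi\ra\le C\tau^{1/24}(\rho/\tau)^{2/3}\le CT^\gamma w .
\]

The remaining bracket in \eqref{map} equals
\[
\frac{2\na\Psi_\sigma\cdot\na\phi}\psi-\frac{|\na\Psi_\sigma|^2\phi}{\psi\Psi_\sigma}+\frac{|\na\phi|^2}\psi .
\]
As $\la1/\psi\ra+\la1/\Psi_\sigma\ra\le C/\rho$, its local norm is at most
\[
C\delta\,\omega(d)\Big(\frac\tau\rho\Big)^{3/8}w+C\delta\,\omega(d)^2\Big(\frac\tau\rho\Big)^{2/3}w
+C\delta^2\Big(\frac\tau\rho\Big)^{3/4}w^2
\le C\Big\{\omega(d)\Big(\frac\tau\rho\Big)^{3/8}+\delta^2\Big\}w .
\]
For $|y|\le R_0$ we have $d\le2T^{9/10}$, and elsewhere \eqref{outer} applies. Altogether,
\[
\|\tilde f\|_*\le C_2\delta^2+C_2\big(T^\gamma+\omega(2T^{9/10})+T^{3/88}\big).
\]
We fix $\delta\le\min\{\delta_0,1/(2C_2)\}$, and then take $T$ small.
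\end{proof}

Compactness comes from the smoothing effect of $\cK$.

\begin{lem}\label{fix}
For this $\delta$ and all small $T$, the map $\mathcal F$ has a fixed point in $\mathcal S$.
\end{lem}
\begin{proof}
We show that $\mathcal F$ maps weakly convergent sequences to strongly convergent ones. As $\mathcal S$ is weakly
compact, $\mathcal F$ is then continuous and compact, and Schauder's theorem applies.

Let $(f_j,\sigma_j)\rightharpoonup(f,\sigma)$ in $\mathcal S$. For $\beta>0$, the values of
$\int_{\tau+\beta}^TH_a\,da$ and the coefficients of $\int_\beta^TP_a\,da$ are bounded linear functionals of
$f\in\mathcal H$. By \eqref{Ha}, the omitted parts of these integrals tend to zero with $\beta$, uniformly on
$\mathcal S$. Hence $\cR f_j\to\cR f$ and $\psi_j\to\psi$ pointwise. By the bounds for the second derivatives,
also $\na\psi_j\to\na\psi$ pointwise.

Fix $t_0<0$. On $[-T,t_0]$ we have $\lambda_j\to\lambda$ pointwise and boundedly. Testing the difference of the
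equations with $u_j-u$ gives
\[
\frac d{dt}\|u_j-u\|_2^2+c\|\na(u_j-u)\|_2^2\le C\|u\|_\infty^2\|u_j-u\|_2^2+C\|(\lambda_j-\lambda)Du\|_2^2 .
\]
So $u_j\to u$ in $C([-T,t_0];L^2)\cap L^2(-T,t_0;H^1)$. By the H\"older bound in \eqref{glob},
$\bar u_j(t)\to\bar u(t)$ for each $t<0$. Since \eqref{hstar} is uniform in $j$, we get $h_{*,j}\to h_*$.

It follows that $\tilde f_j\to\tilde f$ locally in measure. As $|\tilde f_j|\le w$, dominated convergence gives
$\tilde f_j\to\tilde f$ in $\mathcal H$.
\end{proof}

\subsection{Regularity of the fixed point. Proofs of Theorems \ref{main} and \ref{small}}
It remains to check that the fixed point is a smooth solution with the stated behavior.

\begin{proof}[Proof of Theorem \ref{main}]
Let $(f,\sigma)$ be the fixed point from Lemma \ref{fix}. Then $\sigma=3h_*^2$. By \eqref{map} and the definition
of $E_\sigma$,
\[
\psi_t-\Delta\psi=E_\sigma-q\frac{|\na\Psi_\sigma|^2}{\Psi_\sigma}-\sigma+f+\cR f
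=-q\frac{|\na\psi|^2}\psi-u\cdot\na\psi-2m(\Theta)|Du|^2 .
\]
This is \eqref{psi}. Together with \eqref{NS}, it shows that $(u,\Theta)$ solves \eqref{NSF} on $[-T,0)$.

The initial value
\[
\psi(\cdot,-T)=\chi\,(\sigma\bar\psi-P)(\cdot,-T)+(1-\chi)\psi_\infty
\]
is smooth and positive, and it equals $\psi_\infty$ for $|y|\ge\ell_0$. For small $T$ it is at most
$\psi_\infty$, by \eqref{l0} and $|\chi P|\le CT^\gamma\chi$. So $\Theta_0:=\Theta(\cdot,-T)$ has the stated
properties.

To prove smoothness, fix $t_0<0$ and work on $\R^3\times(-T,t_0)$. There $u\in\mathcal W$, and $\Theta$,
$1/\Theta$ and $\na\Theta$ are bounded. The function $\Theta-\Theta_\infty$ solves a linear heat equation with
bounded drift, data in $C_c^\infty$, and source $2\lambda|Du|^2\in L^2\cap L^{40}$. Bounded solutions of this
problem are unique, so $\Theta-\Theta_\infty\in\mathcal W$.

Suppose that all spatial derivatives of $(u,\Theta-\Theta_\infty)$ of order at most $j$ lie in $\mathcal W$. Then
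those of order at most $j+1$ are bounded, and those of order at most $j+2$ lie in $L^2\cap L^{40}$. We
differentiate \eqref{scalar} and the equation for $\Theta$ a total of $j+1$ times, the last time by a difference
quotient. Apart from the principal parts, each resulting product has at most one factor of order $j+2$ and none
of higher order. These products lie in $L^2\cap L^{40}$, so the derivatives of order $j+1$ lie in $\mathcal W$. By
induction and the equations, $(u,\Theta)$ is a smooth solution.

The bound $\psi\ge c\rho$ shows that $\Theta$ is bounded away from $\cC$. By \eqref{psib} and Lemma \ref{soup},
\[
\psi=\sigma\bar\psi+O(\rho\,d^{\gamma/2})=(1+o(1))\,\sigma\bar\rho\qquad\text{as }(y,t)\to(0,0).
\]
After shifting time by $T$, this is \eqref{profile}. Finally, \eqref{ubound} follows from \eqref{glob} and
$\nu<\frac23$.
\end{proof}

For the second theorem we let the ring become thin.

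\begin{proof}[Proof of Theorem \ref{small}]
Condition \eqref{init} is preserved when $u_0$ is multiplied by a nonzero constant. So we can fix such a $u_0$ with
$\|u_0\|_{H^k}<\delta/2$, where $\delta$ is now the number in the theorem. We apply Theorem \ref{main} with
$T<\delta$.

By \eqref{psib} and \eqref{l0}, $\psi\ge\frac12\sigma\bar\psi\ge\frac18\sigma_0\bar\rho$ for $|y|<\ell_0$. Hence
\[
\|\Theta_0-\Theta_\infty\|_s^s\le C\int_{|y|<\ell_0}\Big(\frac{|\ln|y||}{|y|^2}\Big)^{\frac s{\alpha-1}}dy,
\]
with $C$ independent of $\ell_0$ and $T$. Since $s<\alpha-1$, the right side tends to zero with $\ell_0$. It
therefore suffices to choose $\ell_0$ small.
\end{proof}

\end{document}
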